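\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{conjecture}[prop]{Conjecture}
\newtheorem{problem}[prop]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dl}{\operatorname{dl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\numberwithin{equation}{section}

\title{Probabilistic power laws and a Kreknin theorem for groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

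\begin{document}

\begin{abstract}
A theorem of P. M. Neumann, extended to infinite groups by Tointon, says that a group in which two random elements have a good chance of commuting is close to being abelian. We prove theorems of this kind for the equation $x^n=1$, for every $n$, away from finitely many primes. For example, suppose that a finitely generated group is virtually residually-$p$ for some prime $p>n^3$, and that a lazy simple random walk on it ends at a solution of $x^n=1$ with probability not tending to zero. Then the group has a soluble subgroup of finite index whose derived length is bounded in terms of $n$.

The obstacle to such results is the long-standing conjecture that a finite group with a fixed-point-free automorphism of order $n$ has derived length bounded in terms of $n$. Kreknin proved the analogue for Lie rings in 1963, but for groups it seems to have been known only when $n$ is prime or $n=4$. Our main result proves the conjecture for every $n$ and every group whose order has only prime factors greater than $n^3$. We also give an application to twisted conjugacy classes.
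\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Random elements of a finite group can only be likely to commute for an algebraic reason. The classical result to this effect is the following.

\begin{theorem}[P. M. Neumann \cite{neumann}]\label{thm:neumann}
Suppose that two independent uniform elements of a finite group $G$ commute with probability at least $\alpha>0$. Then there are normal subgroups $H\le\Gamma$ of $G$ such that $\Gamma/H$ is abelian and both $|H|$ and $[G:\Gamma]$ are bounded in terms of $\alpha$.
\end{theorem}

Following Antol\'in, Martino and Ventura \cite{amv}, one samples from an infinite group $G$ using a sequence $M=(\mu_i)_{i=1}^\infty$ of probability measures. Tointon \cite{tointon} says that $M$ \emph{measures index uniformly} if $\mu_i(xH)\to1/[G:H]$ uniformly over all cosets $xH$ of all subgroups. He shows that lazy simple random walks and F\o lner sequences in finitely generated groups have this property, and proves a quantitative form of the following.

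\begin{theorem}[Tointon \cite{tointon}]\label{thm:tointon}
Let $G$ be finitely generated and let $(\mu_i)$ measure index uniformly. If the probability that two independent $\mu_i$-random elements commute does not tend to zero, then $G$ is virtually abelian.
\end{theorem}

The central question raised by these theorems is what happens when the commutator is replaced by another word.

\begin{problem}[Larsen--Shalev {\cite[Problem 3.1]{ls}}]\label{prob:ls}
Let $G$ be a finitely generated residually finite group and $w$ a non-trivial word. Suppose that the probability that $w=1$ in the finite quotients of $G$ is bounded away from zero. Must $G$ satisfy a law?
\end{problem}

Amir, Blachar, Gerasimova and Kozma \cite{abgk} pose a finitary version. The answer is positive for simple commutators \cite{shalev.nilp,mtvv} and for linear groups \cite{ls}, and the analogous statement holds for compact analytic groups over non-archimedean local fields \cite{kotvw}. For the word $x^2$, analogues of Theorems \ref{thm:neumann} and \ref{thm:tointon} were proved by Mann \cite{mann} and, for random walks, in \cite{abgk}.

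This paper concerns the word $x^n$, where $n\ge2$ is arbitrary. For a finite group $G$, write $\pr_n(G)$ for the proportion of its elements that satisfy $x^n=1$. For an arbitrary group $G$ with a sequence $M=(\mu_i)$ of probability measures, write
\[
\pr_{n,M}(G)=\limsup_{i\to\infty}\mu_i(\{x\in G:x^n=1\}).
\]

Here one immediately meets an older problem. Suppose that $\varphi$ is an automorphism of a finite group $N$ with $\varphi^n=1$, and that $\varphi$ is \emph{fixed-point-free}, meaning that $C_N(\varphi)=1$. The map $y\mapsto y\varphi(y)^{-1}$ is then injective, hence surjective, and telescoping gives
\begin{equation}\label{eq:norm}
x\,\varphi(x)\cdots\varphi^{n-1}(x)=1\qquad\text{for every }x\in N.
\end{equation}
Thus every element of the coset $N\varphi$ in $N\rtimes\langle\varphi\rangle$ has order dividing $n$, and $\pr_n(N\rtimes\langle\varphi\rangle)\ge1/n$. Any analogue of Theorem \ref{thm:neumann} for $x^n$ must therefore restrict the structure of every such group $N$. For Lie rings there is a well-known restriction of this kind.

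\begin{theorem}[Kreknin \cite{kreknin}; see also \cite{khukhro}]\label{thm:kreknin}
A Lie ring with an automorphism $\varphi$ that satisfies $\varphi^n=1$ and fixes no non-zero element is soluble of derived length at most $2^n-2$.
\end{theorem}

The corresponding assertion for groups has remained a conjecture; see \cite{khukhro,shumyatsky} for discussion.

\begin{conjecture}\label{conj}
A finite group with a fixed-point-free automorphism of order $n$ has derived length bounded in terms of $n$.
\end{conjecture}

For prime $n$ this follows from the theorems of Higman \cite{higman} and Thompson \cite{thompson}, and for $n=4$ it is due to Kov\'acs \cite{kovacs}. We know of no other value of $n$ for which it has been proved. Shalev \cite{shalev.rank} obtained a bound that depends also on the rank of the group, and the Lazard correspondence deals with $p$-groups of class less than $p$.

In general the group is soluble \cite{rowley} and its Fitting height is bounded in terms of $n$ \cite{dade}, so the conjecture is really about $p$-groups. The difficulty is that the Lie ring associated with a $p$-group can have smaller derived length than the group itself.

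Our main theorem proves Conjecture \ref{conj}, for each $n$, at all but finitely many primes, with no hypothesis on the rank, the class or the number of generators. We write $\dl$ for derived length and $\tau(n)$ for the number of divisors of $n$.

\begin{theorem}[Kreknin theorem for $p$-groups]\label{main:p}
Let $P$ be a finite $p$-group with a fixed-point-free automorphism $\varphi$ such that $\varphi^n=1$.
\begin{enumerate}
\item If $p>n^3$ then $\dl(P)$ is bounded in terms of $n$ alone.
\item If $p$ is sufficiently large in terms of $n$ then $\dl(P)<\tau(n)2^{n+1}$.
\item If $p\equiv1\pmod n$ then $\dl(P)<2^{n-1}$.
\end{enumerate}
\end{theorem}

Write $\pi_n$ for the set of primes $p$ such that $p>n^3$ or $p\equiv1\pmod n$.

\begin{corollary}\label{main:fpf}
There exists $d(n)$ such that every finite $\pi_n$-group with a fixed-point-free automorphism of order dividing $n$ is soluble of derived length at most $d(n)$.
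\end{corollary}

This leads to the following counterparts of Theorems \ref{thm:neumann} and \ref{thm:tointon}.

\begin{theorem}[finite groups]\label{main:finite}
Let $G$ be a finite group with $\pr_n(G)\ge\alpha>0$, and let $N$ be a normal $\pi_n$-subgroup of $G$ or of a quotient of $G$. Then $N$ is soluble, and the following hold.
\begin{enumerate}
\item If $\alpha>\frac1{n+1}$, or more generally if every prime factor of $|N|$ exceeds $\alpha^{-1}$, then $\dl(N)\le d(n)$.
\item In all cases $\dl(N)<(d(n)+1)(1+\log_{n+1}\alpha^{-1})$.
\end{enumerate}
\end{theorem}

\begin{theorem}[infinite groups]\label{main:infinite}
Suppose that one of the following holds.
\begin{enumerate}
\item The group $G$ has a finite-index subgroup that is residually a finite $\pi_n$-group, and $\pr_{n,M}(G)>0$ for some sequence $M$ that measures index uniformly.
\item The group $G$ is profinite with an open pro-$\pi_n$ subgroup, and the set of solutions of $x^n=1$ has positive Haar measure.
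\end{enumerate}
Then $G$ has a soluble subgroup of finite index and derived length at most $d(n)$.
\end{theorem}

In particular, these groups satisfy a law, as Problem \ref{prob:ls} asks. They are not assumed to be finitely generated, linear or of finite rank.

\begin{remark*}
By \eqref{eq:norm}, Theorem \ref{main:finite} (1) implies Corollary \ref{main:fpf} in turn, so the passage through fixed-point-free automorphisms cannot be avoided.
\end{remark*}

\begin{remark*}
Infinite Burnside groups show that Theorem \ref{main:infinite} (1) needs some residual hypothesis. Also, `soluble' cannot be replaced by `nilpotent'. Indeed, let $N=\Z[\sqrt{-1}][t^{\pm1}]\rtimes\langle t\rangle\cong\Z^2\wr\Z$, which is residually-$p$ for every $p$. Let $\varphi$ invert $t$ and send a Laurent polynomial $f(t)$ to $\sqrt{-1}f(t^{-1})$. Then every element of the coset $N\varphi$ in $N\rtimes\langle\varphi\rangle$ has order $4$.
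\end{remark*}

We stress that we settle neither Problem \ref{prob:ls} nor Conjecture \ref{conj} in full. We treat only power words, and for each $n$ the conjecture remains open for $p$-groups with $p$ in a finite set of primes, all at most $n^3$. At the end of Section \ref{sec:large} we indicate what goes wrong at these primes.

\bigskip
\noindent\textsc{The method.} Rather than pass to the associated Lie ring of $P$, we look for elements whose action on the abelian normal subgroups of $P$ is unipotent of small degree. Such elements have logarithms, however large the class of $P$ may be. As in Nori's work on subgroups of $\mathrm{GL}_d(\F_p)$ \cite{nori}, the logarithms span a Lie ring. The identity \eqref{eq:norm} shows that Kreknin's theorem applies to this ring, and its derived length does control that of the subgroup generated by the elements concerned. The eigenvalues of $\varphi$ of largest order then supply enough of these elements to exhaust $P$ in boundedly many steps.

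\bigskip
\noindent\textsc{Notation.} We write $[x,y]=x^{-1}y^{-1}xy$, and use $H^{(j)}$, $\gamma_j(H)$ and $\Phi(H)$ for the derived series, lower central series and Frattini subgroup. \emph{Invariant} means $\varphi$-invariant. If $\varphi$ acts on a finite group $B$ of order coprime to that of $\varphi$, and $K\lhd B$ is invariant, then it is standard \cite[Theorem 6.2.2]{gorenstein} that
\begin{equation}\label{eq:coprime}
|C_B(\varphi)|=|C_K(\varphi)|\,|C_{B/K}(\varphi)|.
\end{equation}
Throughout Sections \ref{sec:unip}--\ref{sec:split}, $p>n$ is a prime and $P$ is a finite $p$-group with a fixed-point-free automorphism $\varphi$ satisfying $\varphi^n=1$. By \eqref{eq:coprime}, $\varphi$ is fixed-point-free on every invariant section of $P$. We put $k=2^n-2$.

\bigskip
\noindent\textsc{Outline of the paper.} Section \ref{sec:unip} shows that the unipotent elements generate a subgroup of bounded derived length, and Section \ref{sec:weights} constructs such elements. Parts (1) and (2) of Theorem \ref{main:p} follow in Section \ref{sec:large}, and part (3) is proved by a separate argument in Section \ref{sec:split}. Section \ref{sec:prob} deduces Corollary \ref{main:fpf} and Theorems \ref{main:finite} and \ref{main:infinite}. Section \ref{sec:twisted} contains the application to twisted conjugacy classes.

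\section{The subgroup generated by the unipotent elements}\label{sec:unip}

\begin{definition}[unipotent elements]
An element $x\in P$ is \emph{$r$-unipotent} if $(x-1)^r$ acts as zero on every abelian normal invariant subgroup of $P$, viewed as a $\Z P$-module by conjugation. We write $U_r(P)$ for the subgroup generated by the $r$-unipotent elements.
\end{definition}

The set of $r$-unipotent elements is preserved by conjugation and by $\varphi$, so $U_r(P)$ is normal and invariant. The aim of this section is the following.

\begin{prop}\label{prop:unip}
If $n(r-1)<p$ then $\dl(U_r(P))\le2k+3<2^{n+1}$.
\end{prop}

We need two lemmas, the first of which is polynomial interpolation.

\begin{lemma}\label{lem:interp}
Let $E_0\le E$ be finite abelian $p$-groups and let $c_0,\ldots,c_{p-1}\in E$. If $\sum_l\lambda^lc_l\in E_0$ for every $\lambda\in\Z$, then every $c_l$ belongs to $E_0$.
\end{lemma}
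\begin{proof}
The Vandermonde determinant of $0,1,\ldots,p-1$ is coprime to $p$.
\end{proof}

The second lemma passes from Lie rings back to groups.

\begin{lemma}\label{lem:back}
Let $\g$ be a Lie ring with $\g^{(k)}=0$, and let a group $U$ act on $\g$ by automorphisms. Suppose that $U$ is generated by elements each of which acts as an integer polynomial in $\ad a$ for some $a\in\g$. Then $U^{(2k)}$ acts trivially on $\g$.
\end{lemma}
\begin{proof}
Let $K_j$ be the kernel of the action of $U$ on $\g/\g^{(j)}$, so that $K_0=U$. It suffices to show that $K_j''\le K_{j+1}$.

Put $W=\g^{(j)}/\g^{(j+1)}$. If $u\in K_j$, $a\in\g$ and $w\in\g^{(j)}$, then $ua-a\in\g^{(j)}$, and so
\[
u[a,w]=[ua,uw]\equiv[a,uw]\pmod{\g^{(j+1)}}.
\]
The action of $K_j$ on $W$ thus commutes with every $\ad a$, and hence with the action of $U$. In particular $K_j'$ acts trivially on $W$. The automorphisms of the abelian group $\g/\g^{(j+1)}$ that are trivial on both $W$ and $\g/\g^{(j)}$ commute with one another, so $K_j''\le K_{j+1}$.
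\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unip}]
Let $A$ be maximal among the abelian normal invariant subgroups of $P$, and let $C=C_P(A)$. We first recall why $C$ has class at most $2$. If it had class $c\ge3$ then $\gamma_{c-1}(C)$ would be abelian, so $A\gamma_{c-1}(C)$ would be abelian, normal and invariant. This would give $\gamma_{c-1}(C)\le A\le Z(C)$, a contradiction. It therefore suffices to show that the image $U$ of $U_r(P)$ in the ring $E=\End(A)$ has derived length at most $2k+1$.

Conjugation by $\varphi|_A$ is an automorphism of $E$, which we also call $\varphi$. Let $X\subset E$ be the set of images of $r$-unipotent elements. It generates $U$, and it is preserved by $\varphi$ and by conjugation by $U$. Since $2r-2\le n(r-1)<p$, every positive integer up to $2r-2$ is invertible in $E$. For $x\in X$ we may therefore define
\[
a=\log x=\sum_{l=1}^{r-1}\frac{(-1)^{l-1}}l(x-1)^l.
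\]
Then
\begin{equation}\label{eq:exp}
a^r=0\qquad\text{and}\qquad x^\lambda=\sum_{l=0}^{r-1}\frac{\lambda^l}{l!}a^l\quad\text{for every }\lambda\in\Z.
\end{equation}
Indeed, these identities hold in $\mathbb{Q}[x]/((x-1)^r)$, and hence in its subring $\Z_{(p)}[x]/((x-1)^r)$, which maps to $E$.

Let $\g$ be the additive subgroup of $E$ generated by $\{\log x:x\in X\}$. It is preserved by $\varphi$ and by conjugation by $U$. For $x\in X$, $a=\log x$ and $b\in\g$, equation \eqref{eq:exp} gives
\begin{equation}\label{eq:Ad}
x^\lambda bx^{-\lambda}=\sum_{l=0}^{2r-2}\frac{\lambda^l}{l!}(\ad a)^lb,
\end{equation}
where $(\ad a)b=ab-ba$. The left-hand side lies in $\g$ for every $\lambda\in\Z$, so $ab-ba\in\g$ by Lemma \ref{lem:interp}. Thus $\g$ is a Lie subring of $E$.

Next, \eqref{eq:norm} gives
\[
x^\lambda\varphi(x)^\lambda\cdots\varphi^{n-1}(x)^\lambda-1=0\qquad\text{for every }\lambda\in\Z.
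\]
By \eqref{eq:exp}, the left-hand side is a polynomial in $\lambda$ of degree at most $n(r-1)<p$. Its linear coefficient vanishes by Lemma \ref{lem:interp}, which means that
\[
a+\varphi(a)+\cdots+\varphi^{n-1}(a)=0.
\]
By additivity the same is true for every $a\in\g$. An element $b\in\g$ fixed by $\varphi$ therefore satisfies $nb=0$, so $b=0$. Theorem \ref{thm:kreknin} now gives $\g^{(k)}=0$.

Finally, take $\lambda=1$ in \eqref{eq:Ad}. Since $\g$ is a finite $p$-group, the coefficients $1/l!$ can be replaced by integers, so Lemma \ref{lem:back} applies and $U^{(2k)}$ centralises $\g$. By \eqref{eq:exp} it then centralises $X$, and so $U^{(2k+1)}=1$.
\end{proof}

\section{Unipotent elements from weights of largest order}\label{sec:weights}

In this section we find subgroups of $P$ that have bounded class and that contain many unipotent elements.

Let $\OO=\Z_p[\zeta]$, where $\zeta$ is a primitive $n$th root of unity. As $p\nmid n$, this is a local ring with maximal ideal $p\OO$, and it is free of finite rank over $\Z_p$. Every $\OO\langle\varphi\rangle$-module $V$ is the direct sum of its eigenspaces $V_\beta$, where $\beta$ ranges over $\langle\zeta\rangle$. We call $\beta$ a \emph{weight} of $V$ if $V_\beta\ne0$.

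For a finite abelian $p$-group $A$ write $\widetilde A=A\otimes_{\Z_p}\OO$. A \emph{weight of $P$} is a weight of $\widetilde A$ for some abelian invariant section $A$ of $P$. By passing to a composition factor, $A$ can always be taken to be an irreducible $\F_p\langle\varphi\rangle$-module. Since $\varphi$ is fixed-point-free, $1$ is not a weight of $P$. The weights of an irreducible $\F_p\langle\varphi\rangle$-module form a single Galois orbit, so they all have the same order, and the module has dimension at most $n-1$.

\begin{definition}[pieces]
An invariant subgroup $Y\ne1$ of $P$ is an \emph{$m$-piece} if $Y/\Phi(Y)$ is an irreducible $\F_p\langle\varphi\rangle$-module whose weights have order $m$.
\end{definition}

The following standard argument shows that pieces account for all of the weights of $P$.

\begin{lemma}\label{lem:lift}
Let $B/K$ be an invariant section of $P$ that is an irreducible $\F_p\langle\varphi\rangle$-module. Then there is an invariant subgroup $Y\le B$ such that $YK=B$ and $Y/\Phi(Y)\cong B/K$ as modules.
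\end{lemma}
\begin{proof}
Take $Y$ minimal among the invariant subgroups with $YK=B$. By Maschke's theorem, some submodule $Y_1/\Phi(Y)$ of $Y/\Phi(Y)$ maps isomorphically onto $B/K$. Minimality forces $Y_1=Y$.
\end{proof}

For the rest of this section we fix a divisor $m\ge2$ of $n$, and \emph{assume that every weight of $P$ has order at most $m$}. We put
\[
s=n-1,\qquad r=(n-1)(n-2)+1.
\]
Thus $s!$ is invertible in $\OO$, and among any $r$ objects of at most $n-1$ types there are $s$ of the same type.

\begin{lemma}\label{lem:nil}
Let $V$ be an $\OO\langle\varphi\rangle$-module whose weights are all weights of $P$. Let $T$ be an $\OO$-endomorphism of $V$ with $\varphi T\varphi^{-1}=\omega T$, where $\omega\in\langle\zeta\rangle$ has order $m$. Then $T^s=0$.
\end{lemma}
\begin{proof}
We have $T^jV_\beta\subset V_{\beta\omega^j}$ and $m-1\le s$, so it suffices to show that each coset $\beta\langle\omega\rangle$ contains an element that is not a weight of $P$. If $\beta\in\langle\omega\rangle$ then $1$ is such an element. Otherwise $\langle\beta,\omega\rangle$ is cyclic of order greater than $m$, and $\beta$ generates its quotient by $\langle\omega\rangle$. Every generator of a quotient of a finite cyclic group lifts to a generator of the group, so $\beta\langle\omega\rangle$ contains an element of order greater than $m$.
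\end{proof}

The next lemma rests on the computation familiar from the Kleinecke--Shirokov theorem \cite{kleinecke}.

\begin{lemma}\label{lem:lie}
Let $L$ be a nilpotent Lie $\OO$-algebra of class at most $c$, generated by $t_1,\ldots,t_f$ with $f\le n-1$. Let $W$ be an $L$-module with $t_i^sW=0$ for every $i$. Then every product of $r^c$ elements of $L$ acts as zero on $W$.
\end{lemma}
\begin{proof}
If $c=1$ then the $t_i$ commute and span $L$, and every monomial of degree $r$ in them is divisible by some $t_i^s$.

Let $c\ge2$. The central ideal $Z=\gamma_c(L)$ is spanned by the elements $[b,t_i]$ with $b\in\gamma_{c-1}(L)$. For $b_1,\ldots,b_s\in\gamma_{c-1}(L)$, the Leibniz rule in $\End(W)$ and the centrality of the $[b_j,t_i]$ give
\[
0=(\ad b_1)\cdots(\ad b_s)(t_i^s)=s!\,[b_1,t_i]\cdots[b_s,t_i].
\]
Hence $Z^rW=0$. Each of the $r$ quotients $Z^jW/Z^{j+1}W$ is a module for $L/Z$, and the lemma follows by induction on $c$.
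\end{proof}

If $Y$ is an $m$-piece then, by Nakayama's lemma, $\widetilde{Y/Y'}$ is generated over $\OO$ by eigenvectors $t_1,\ldots,t_f$ of $\varphi$, where $f\le n-1$ and the eigenvalues $\omega_1,\ldots,\omega_f$ have order $m$. We use this notation in the next two proofs.

\begin{prop}\label{prop:class}
There exists $h=h(n)$ such that every $m$-piece $Y$ has class at most $h$. Moreover, every element of $Y$ is $r^h$-unipotent.
\end{prop}
\begin{proof}
Let $L(Y)=\bigoplus_j\gamma_j(Y)/\gamma_{j+1}(Y)$ be the associated Lie ring, and let $L=L(Y)\otimes_{\Z_p}\OO$. This algebra has the same class as $Y$ and is generated by $t_1,\ldots,t_f$. Theorem \ref{thm:kreknin} gives $L^{(k)}=0$, and Lemma \ref{lem:nil} gives $(\ad t_i)^s=0$.

Put $c_1=1$ and $c_{j+1}=c_j+r^{c_j}$. If $L/L^{(j)}$ has class at most $c_j$ then Lemma \ref{lem:lie}, applied to its action on $L^{(j)}/L^{(j+1)}$, shows that $L/L^{(j+1)}$ has class at most $c_{j+1}$. We may therefore take $h=c_k$.

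Now let $A$ be an abelian normal invariant subgroup of $P$, and put $A_0=A$ and $A_{j+1}=[A_j,Y]$. Commutation makes $\bigoplus_j\widetilde{A_j/A_{j+1}}$ an $L$-module, on which $t_i^s=0$ by Lemma \ref{lem:nil}. Lemma \ref{lem:lie} gives $A_{r^h}=A_{r^h+1}$, and so $A_{r^h}=1$ since $P$ is nilpotent.
\end{proof}

This already suffices when $p$ is very large. To reach every $p>n^3$ we need a much better bound on the degree of unipotence, which is available at the bottom of a piece.

\begin{prop}\label{prop:bottom}
If $Y$ is an $m$-piece of class $c$ then $\gamma_c(Y)\le U_r(P)$.
\end{prop}
\begin{proof}
Let $A$ be an abelian normal invariant subgroup of $P$, and let $\Delta$ be the augmentation ideal of $\OO Y$. Let $R$ and $I$ be the images of $\OO Y$ and $\Delta$ in $\End_\OO(\widetilde A)$. The ideal $I$ is nilpotent because $P$ is. We use the same symbol for an element of $\OO Y$ and for its image in $R$.

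The natural isomorphism $\Delta/\Delta^2\cong\widetilde{Y/Y'}$ commutes with $\varphi$, so we may lift each $t_i$ to an element $T_i\in\Delta$ with $\varphi(T_i)=\omega_iT_i$. Then
\begin{equation}\label{eq:gens}
\Delta=\OO T_1+\cdots+\OO T_f+\Delta^2,
\end{equation}
and $T_i^s=0$ in $R$ by Lemma \ref{lem:nil}.

If $c=1$ then $R$ is commutative, so every monomial of degree $r$ in the $T_i$ vanishes in $R$. By \eqref{eq:gens} we have $I^r=I^{r+1}$, and hence $I^r=0$. As $A$ was arbitrary, every element of $Y$ is $r$-unipotent.

Now let $c\ge2$, and fix $y\in\gamma_{c-1}(Y)$. The map $\kappa(x)=[x,y]$ is a homomorphism from $Y$ to its centre. Extend it to an algebra homomorphism from $\OO Y$ to the centre of $R$, and put $J=\kappa(\Delta)R$. This ideal lies in $I$ and is generated by central elements, so $IJ=JI$. We will show that $J^r=0$. It will follow that every $[x,y]$ with $x\in Y$ is $r$-unipotent, and these elements generate $\gamma_c(Y)$ as $y$ varies.

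Define $D:R\to R$ by $D(u)=y^{-1}uy-u$. For $x\in Y$ we have $D(x)=x(\kappa(x)-1)$, and $D$ is linear over the centre of $R$. It follows that $D(J^l)\subset J^{l+1}$ for all $l\ge0$, and that
\begin{equation}\label{eq:D}
D(T)\equiv\kappa(T)\pmod{IJ}\qquad\text{for every }T\in\Delta.
\end{equation}
Take $T=T_i$, and apply the rule $D(u_1\cdots u_s)=\prod_j(u_j+D(u_j))-\prod_ju_j$ repeatedly. This expresses $D^s(T^s)$ as an integer combination of products
\[
D^{l_1}(T)\cdots D^{l_s}(T)\qquad\text{with }l_1+\cdots+l_s\ge s,
\]
in which $D(T)^s$ has coefficient $s!$. In each of the other products, either $l_1+\cdots+l_s>s$ or some $l_j=0$, and in both cases the product lies in $IJ^s$. Since $T^s=0$ in $R$, we deduce from \eqref{eq:D} that
\[
\kappa(T_i)^s\in IJ^s\qquad\text{for every }i.
\]
By \eqref{eq:gens}, the ideal $J^r$ is generated modulo $J^{r+1}$ by the monomials of degree $r$ in the central elements $\kappa(T_i)$. Each such monomial is divisible by some $\kappa(T_i)^s$, and so lies in $IJ^r$. Thus $J^r=IJ^r$, and $J^r=0$ because $I$ is nilpotent.
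\end{proof}

\section{Derived length for large primes}\label{sec:large}

We now combine the results of the last two sections.

\begin{proof}[Proof of Theorem \ref{main:p} (1)]
Let $r=(n-1)(n-2)+1$, so that $n(r-1)<p$, and let $h$ be as in Proposition \ref{prop:class}. Assume that $P\ne1$, and let $m$ be the largest order of a weight of $P$. Define normal invariant subgroups $Q_j$ of $P$ by
\[
Q_0=1,\qquad Q_{j+1}/Q_j=U_r(P/Q_j).
\]
Proposition \ref{prop:unip} gives $\dl(Q_h)<h2^{n+1}$.

Let $Y$ be an $m$-piece of $P$. Every weight of $P/Q_j$ has order at most $m$, and the image of $Y$ in $P/Q_j$ is either trivial or an $m$-piece. In the second case, Proposition \ref{prop:bottom} shows that the image of $Y$ in $P/Q_{j+1}$ has strictly smaller class. Since $Y$ has class at most $h$, it follows that $Y\le Q_h$.

If $P/Q_h$ had a weight of order $m$, then this would be a weight of an irreducible invariant section $B/K$ of $P$ with $Q_h\le K$. Lemma \ref{lem:lift} would give an $m$-piece $Y$ with $YK=B$, which is impossible since $Y\le Q_h\le K$. So every weight of $P/Q_h$ has order less than $m$.

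Now repeat the argument with $P/Q_h$ in place of $P$. The orders of weights are divisors of $n$ other than $1$, and a $p$-group with no weights is trivial, so the process ends after fewer than $\tau(n)$ steps. Hence $\dl(P)<\tau(n)h2^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:p} (2)]
Suppose that $p>nr^h$. By Proposition \ref{prop:class}, every $m$-piece lies in $U_{r^h}(P)$, and by Proposition \ref{prop:unip} this subgroup has derived length less than $2^{n+1}$. Use it in place of $Q_h$ in the previous proof.
\end{proof}

\begin{remark*}
The full strength of the hypothesis $p>n^3$ is used only to extract the linear term from \eqref{eq:norm}. For $p<n$ there is a further obstruction, since Lemma \ref{lem:lie} then fails: the operators $X$ and $d/dX$ on $\F_p[X]/(X^p)$ have vanishing $p$th powers, but their commutator is invertible.
\end{remark*}

\section{Derived length for primes congruent to $1$ modulo $n$}\label{sec:split}

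In this section we assume that $p\equiv1\pmod n$, so that $\zeta\in\Z_p$. We show that Kreknin's own induction \cite{kreknin} can then be carried out in the group, provided that each subgroup arising is studied through its own lower central series.

For an invariant subgroup $H\le P$ and integers $1\le j\le n-1$ and $0\le l\le n-1$, put
\[
H_j=\{x\in H:\varphi(x)=x^{\zeta^j}\},\qquad H_{>l}=\langle H_{l+1},\ldots,H_{n-1}\rangle.
\]
The subgroups $H_{>l}$ are invariant, and $H_{>n-1}=1$.

\begin{lemma}\label{lem:eigen}
Let $H/K$ be an abelian invariant section of $P$. Then every $b\in H/K$ with $\varphi(b)=b^{\zeta^j}$ is the image of an element of $H_j$. In particular $H=H_{>0}$.
\end{lemma}
\begin{proof}
We may assume that $b\ne1$. Lemma \ref{lem:lift}, applied to the section $\langle b\rangle/\langle b^p\rangle$, gives a cyclic invariant subgroup $Y\le H$ that maps onto $\langle b\rangle$. An automorphism of $Y$ of order dividing $n$ has the form $y\mapsto y^{\zeta^i}$. For $\varphi$ we must have $\zeta^i\equiv\zeta^j\pmod p$, so $\zeta^i=\zeta^j$ and $Y\subset H_j$. For the last assertion, take $K=\Phi(H)$.
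\end{proof}

\begin{lemma}\label{lem:step}
Let $1\le l\le n-1$, and let $S$ be an invariant subgroup of $P$ with $S=S_{>l-1}$. Then $(S')_l\subset S_{>l}$.
\end{lemma}
\begin{proof}
Write $T=S_{>l}$ and $\gamma_c=\gamma_c(S)$, and let $c\ge2$. By Lemma \ref{lem:eigen}, the group $\gamma_c/\gamma_{c+1}$ is generated by the images of commutators $[y,x]$ with $y\in(\gamma_{c-1})_i$ and $x\in S_j$, where $1\le i\le n-1$ and $l\le j\le n-1$. The image of $[y,x]$ lies in the $\zeta^{i+j}$-eigenspace. If $i+j\equiv l\pmod n$ then $i+j=n+l$, which forces $i,j>l$ and hence $[y,x]\in T$. So the $\zeta^l$-eigenspace of $\gamma_c/\gamma_{c+1}$ lies in the image of $T$.

Since $\gamma_c/\gamma_{c+1}$ is central in $S/\gamma_{c+1}$, the subgroup $T\gamma_{c+1}$ is normal in $T\gamma_c$. The quotient is an equivariant image of $\gamma_c/\gamma_{c+1}$, and we have just shown that its $\zeta^l$-eigenspace is trivial. Any element of $S_l$ that lies in $T\gamma_c$ therefore lies in $T\gamma_{c+1}$. Starting from $c=2$, we obtain $(S')_l\subset T$.
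\end{proof}

\begin{proof}[Proof of Theorem \ref{main:p} (3)]
We show by induction on $l$ that $H^{(2^l-1)}\le H_{>l}$ for every invariant subgroup $H$. The theorem is the case $l=n-1$, and the case $l=0$ is Lemma \ref{lem:eigen}.

Let $l\ge1$, and put $S=H_{>l-1}$ and $K=H^{(2^{l-1})}$. The inductive hypothesis gives $K\le S'$. Since $S=S_{>l-1}$, Lemma \ref{lem:step} gives $K_l\subset H_{>l}$, and hence $K_{>l-1}\le H_{>l}$. Applying the inductive hypothesis to $K$, we conclude that
\[
H^{(2^l-1)}=K^{(2^{l-1}-1)}\le K_{>l-1}\le H_{>l}.\qedhere
\]
\end{proof}

\section{Groups with many solutions of $x^n=1$}\label{sec:prob}

In this section we deduce the remaining results stated in the introduction. Note that every prime in $\pi_n$ is odd and at least $n+1$. In particular, finite $\pi_n$-groups are soluble by the Feit--Thompson theorem \cite{ft}. We also use the following.

\begin{theorem}[Turull \cite{turull}]\label{thm:turull}
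Let a finite soluble group $A$ act on a finite soluble group $N$ of coprime order, and suppose that $|A|$ is a product of $\ell$ primes, not necessarily distinct. Then the Fitting height of $N$ exceeds that of $C_N(A)$ by at most $2\ell$.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{main:fpf}]
By Theorem \ref{thm:turull}, the length of the Fitting series is bounded in terms of $n$. Each of its factors is a direct product of invariant $p$-groups with $p\in\pi_n$. The automorphism is fixed-point-free on these by \eqref{eq:coprime}, so Theorem \ref{main:p} bounds their derived lengths.
\end{proof}

The link with probability is the following count.

\begin{lemma}\label{lem:count}
Let $N$ be a normal subgroup of a finite group $G$, with $|N|$ coprime to $n$, and let $g\in G$ satisfy $g^n=1$. Then the proportion of elements $x\in gN$ with $x^n=1$ is exactly $1/|C_N(g)|$.
\end{lemma}
\begin{proof}
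If $x\in gN$ and $x^n=1$, then $\langle x\rangle$ and $\langle g\rangle$ are both complements to $N$ in $N\langle g\rangle$. By the Schur--Zassenhaus theorem, some $N$-conjugate of $g$ lies in $\langle x\rangle\cap gN=\{x\}$. So the solutions in $gN$ are precisely the $N$-conjugates of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:finite}]
Passing to a quotient does not decrease $\pr_n$, so we may assume that $N\lhd G$. In some coset of $N$ the proportion of solutions of $x^n=1$ is at least $\alpha$. Lemma \ref{lem:count} then gives $g\in G$ with $g^n=1$ and $|C_N(g)|\le\alpha^{-1}$. Under the hypothesis of (1) this forces $C_N(g)=1$, and Corollary \ref{main:fpf} applies.

For (2), put $e=d(n)+1$ and $j=\lfloor\dl(N)/e\rfloor$. For $0\le i<j$, the section $N^{(ie)}/N^{((i+1)e)}$ has derived length $e$. By Corollary \ref{main:fpf} the centraliser of $g$ in this section is non-trivial, and so has order at least $n+1$. Now \eqref{eq:coprime} gives $(n+1)^j\le\alpha^{-1}$, and (2) follows because $\dl(N)<e(j+1)$.
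\end{proof}

In an infinite group, the dependence on $\alpha$ can be removed by passing to a subgroup of finite index.

\begin{prop}\label{prop:residual}
Let $N$ be a normal subgroup of finite index in a group $G$. Let $\mathcal K$ be a non-empty family of normal subgroups of $G$ contained in $N$, closed under finite intersections and with trivial intersection. Suppose that, for some $\alpha>0$ and every $K\in\mathcal K$, the quotient $N/K$ is a finite $\pi_n$-group and $\pr_n(G/K)\ge\alpha$. Then some member of $\mathcal K$ is soluble of derived length at most $d(n)$.
\end{prop}
\begin{proof}
For a coset $C$ of $N$ and for $K\in\mathcal K$, let $\rho_K(C)$ be the proportion of elements of $C/K\subset G/K$ that satisfy $x^n=1$. This does not increase when $K$ is made smaller. There is a coset $C$ with $\rho_K(C)\ge\alpha$ for all $K$: otherwise we could choose for each of the finitely many cosets a subgroup $K$ violating this, and the intersection of these subgroups would contradict the hypothesis.

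By Lemma \ref{lem:count}, each $\rho_K(C)$ is the reciprocal of an integer at most $\alpha^{-1}$. We may therefore choose $K_0\in\mathcal K$ minimising it. Let $K\in\mathcal K$ with $K\le K_0$, and choose $g\in C/K$ with $g^n=1$. Since $\rho_K(C)=\rho_{K_0}(C)$, Lemma \ref{lem:count} gives $|C_{N/K}(g)|=|C_{N/K_0}(g)|$. By \eqref{eq:coprime}, $g$ acts without non-trivial fixed points on $K_0/K$, and so $K_0^{(d(n))}\le K$ by Corollary \ref{main:fpf}. These subgroups $K$ have trivial intersection, so $K_0^{(d(n))}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:infinite}]
In case (1), let $N$ be the normal core of the given finite-index subgroup. Let $\mathcal K$ consist of all $K\lhd G$ such that $K\le N$ and $N/K$ is a finite $\pi_n$-group. A normal subgroup of $N$ has finitely many conjugates in $G$, so if the quotient by it is a finite $\pi_n$-group then its core belongs to $\mathcal K$. Hence $\mathcal K$ has trivial intersection. Since $M$ measures index uniformly, the images of the $\mu_i$ converge to the uniform measure on each $G/K$, and so $\pr_n(G/K)\ge\pr_{n,M}(G)$. Proposition \ref{prop:residual} now applies.

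In case (2), let $N$ be an open normal pro-$\pi_n$ subgroup, and let $\mathcal K$ consist of the open normal subgroups of $G$ contained in $N$. Each $\pr_n(G/K)$ is at least the Haar measure of the set of solutions of $x^n=1$, so Proposition \ref{prop:residual} applies again.
\end{proof}

\section{An application to twisted conjugacy classes}\label{sec:twisted}

Given an automorphism $\varphi$ of a group $N$, the \emph{twisted conjugacy classes} of $\varphi$ are the orbits of the action $y\cdot x=yx\varphi(y)^{-1}$ of $N$ on itself. Fel'shtyn and Troitsky \cite{felshtyn} conjectured that a finitely generated residually finite group is virtually soluble if one of its automorphisms has only finitely many twisted conjugacy classes. Jabara \cite{jabara} treated automorphisms of prime order. Our results cover every finite order, for groups that are residually-$\pi_n$.

\begin{corollary}
Let $N$ be residually a finite $\pi_n$-group. Suppose that $N$ has an automorphism $\varphi$ of order $n$ with finitely many twisted conjugacy classes. Then $N$ has a soluble subgroup of finite index and derived length at most $d(n)$.
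\end{corollary}
\begin{proof}
Let $q$ be the number of twisted conjugacy classes, and put $G=N\rtimes\langle\varphi\rangle$. Define $\mathcal K$ as in case (1) of the proof of Theorem \ref{main:infinite}.

For $K\in\mathcal K$, the finite group $N/K$ has at most $q$ twisted conjugacy classes. The orbit--stabiliser theorem expresses $1$ as a sum of at most $q$ reciprocals of positive integers, one of which is $1/|C_{N/K}(\varphi)|$. As in Landau's argument for ordinary conjugacy classes, there are only finitely many such expressions, so $|C_{N/K}(\varphi)|\le b$ for some $b$ depending only on $q$. Lemma \ref{lem:count} gives $\pr_n(G/K)\ge1/(nb)$, and the result follows from Proposition \ref{prop:residual}.
\end{proof}

\end{document}
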